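\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,thm-restate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{openproblem}{Open Problem}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\str}{\operatorname{str}}

\title{Which Metrics Embed into Low Dimensional $\ell_1$?\\ A Characterization via $L_p$ and Lipschitz Truncation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Some $n$-point subsets of $\ell_1$ need $n^{\Omega(1)}$ dimensions at constant distortion. Others, such as tree metrics and the disagreement metrics of tree Ising models, need only $\polylog(n)$. Dimension reduction has been established for a short list of structured families, with no criterion that separates the two kinds of examples.

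We give such a criterion for all finite metric spaces: the dimension that a metric needs in $\ell_1$ is governed by the largest $p$ for which it embeds into $L_p$. It is well known that $\ell_1^k$ embeds into $L_p$ for $p=1+1/\log k$. We prove a converse. Any $n$ points of $L_p$, where $p=1+\delta\le 2$, embed with distortion $1+\epsilon$ into $\ell_1$ of dimension $(O(1+\delta\log n)/\epsilon)^{2+1/\delta}\log n$. In particular, a family of metrics embeds into $n^{o(1)}$ dimensions with constant distortion if and only if it embeds into $L_p$ for some $p=1+\omega(1/\log n)$. A new lower bound shows that our dimension is optimal up to a constant in the exponent whenever $\delta\ge(\log n)^{-1/10}$. We also settle the questions of Charikar, Compton and Pabbaraju on Bayesian networks of treewidth one and two.

\tableofcontents

\section{Introduction}

The Johnson--Lindenstrauss lemma has no analogue in $\ell_1$. Brinkman and Charikar \cite{BC05} found $n$-point subsets of $\ell_1$ that need $n^{\Omega(1/D^2)}$ dimensions at distortion $D$. On the other hand, $\polylog(n)$ dimensions and constant distortion suffice for trees and outerplanar graphs \cite{CS02,LdMM13}. Charikar, Compton and Pabbaraju \cite{CCP23} showed the same for the metric $\Pr[X_i\neq X_j]$ of a tree Ising model, and they drew attention to how little is understood beyond such examples. This leaves a basic question: \emph{What property of a metric decides whether it fits into low dimensional $\ell_1$?}

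A necessary condition comes from the proof of the Brinkman--Charikar theorem by Lee and Naor \cite{LN04}. In $k$ dimensions, the $\ell_1$ and $\ell_p$ norms agree up to a constant factor when $p=1+1/\log k$. A metric that fits into $\ell_1^k$ therefore embeds into $L_p$ for this $p$, and it must obey the inequalities that follow from the uniform convexity of $L_p$. This condition looks much weaker than low dimension, because $L_p$ is infinite dimensional.

Our main result is that the condition is also sufficient, up to a factor of $\log\log n$ in $\log k$. Every $n$-point subset of $L_p$ embeds almost isometrically into $\ell_1$ of dimension $(\log n)^{O(1/(p-1))}$, and the bound improves further when $p$ is very close to $1$. Thus the tradeoff between dimension and distortion for any individual metric can be read off from its distortion in the spaces $L_p$. The proof rests on a general tool for \emph{truncating} a random embedding into the line. If large stretches contribute little to the expected distance of each pair, then we can remove them for all pairs and at all scales at once.

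We then show that the $\log\log n$ factor cannot be removed: some subsets of $L_p$ need $(\log n)^{\Omega(1/(p-1))}$ dimensions in $\ell_1$. These sets lie isometrically in $L_p$, so the argument of Lee and Naor cannot detect this obstruction, and we use a different one. Finally, we return to the graphical models of \cite{CCP23}. We show that all binary Bayesian networks of treewidth one admit dimension reduction, and that treewidth two already rules it out.

\paragraph*{Related Work:}
We refer to \cite{Naor18} for a survey of metric dimension reduction. Further lower bounds in $\ell_1$ appear in \cite{ACNN11,Regev13}. Any $n$ points of $\ell_1$ embed with distortion $1+\epsilon$ into $O(n/\epsilon^2)$ dimensions \cite{NR13}.

The embedding of $L_p$ into $L_1$ by $p$-stable random variables is classical \cite{BDK66}. Johnson and Schechtman \cite{JS82} embedded $\ell_p^m$ almost isometrically into $\ell_1^{O(m)}$, for fixed $1<p<2$. A recent preprint \cite{OAI26} embeds any $n$ points of $L_p$ into $\ell_p$ of dimension $n^{o(1)}$, for fixed $p$ and fixed distortion greater than $1$. Together these give dimension $n^{o(1)}$ in $\ell_1$, which to our knowledge is the best previous bound. We obtain $\polylog(n)$ for fixed $p$. The characterization also needs $p$ to tend to $1$ with $n$, a range that those results do not address. Linear maps cannot give such bounds \cite{CS02,LMN05}.

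Closest to our upper bound is the work of Bartal and Gottlieb \cite{BG14}, who build on \cite{OR02}. They damp the tails of a $p$-stable projection with a sine function, which preserves the distances in a bounded range. The truncated metrics of \cite{CCP23} likewise flatten the distances above a cap. Our truncation limits slopes instead of values, and it preserves all distances. It uses the random partitions of \cite{CKR05,FRT04,MN07}. Averaging over such partitions and over a random shift of the scales comes from the Lipschitz extension method of Lee and Naor \cite{LN05}. Summing ball growth over the scales is as in \cite{FRT04,KLMN05}.

The linear obstruction behind our lower bound is of the kind found by Figiel, Johnson and Schechtman \cite{FJS88}, who showed that natural copies of Euclidean space in $L_1$ do not factor through low dimensional $\ell_1$. Passing from a nonlinear map to a linear one by averaging is also a known method \cite{JMS09,GNS12}. Our contribution there is a way to do it on very few points. For $p>2$, Naor and Ren \cite{NR26} recently proved a lower bound for embeddings into $\ell_p^k$ by a different argument.

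\section{Overview of Results}

\subsection{Characterizing Dimension Reduction}

For a finite metric space $X$, let $c_p(X)$ be the least distortion of an embedding into $L_p$, and let $c_1^k(X)$ be the least distortion of an embedding into $\ell_1^k$. Our main result compares these quantities in both directions.

\begin{restatable}[Characterization]{theorem}{thmmain}\label{thm:main}
There is an absolute constant $C$ such that the following holds for every metric space $X$ with $n\ge2$ points and every $\epsilon\in(0,1]$.
\begin{enumerate}
\item[(a)] If $k\ge3$ and $p=1+\epsilon/\ln k$, then $c_p(X)\le e^{\epsilon}\,c_1^k(X)$.
\item[(b)] If $p=1+\delta$ with $0<\delta\le1$, and
\[
k\ \ge\ \left(\frac{C(1+\delta\ln n)}{\epsilon}\right)^{2+1/\delta}\ln n,
\]
then $c_1^k(X)\le(1+\epsilon)\,c_p(X)$.
\end{enumerate}
\end{restatable}

Part (a) is the observation of \cite{LN04}, and part (b) is new. The two parts have the following consequence. In it, a family \emph{embeds} if all its members embed with a common bound on the distortion, $n$ is the size of the member, and $p=p(n)\in(1,2]$.

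\begin{restatable}[Families that admit dimension reduction]{corollary}{corfamilies}\label{cor:families}
Let $\mathcal{F}$ be any family of finite metric spaces, and fix $0<a<1$. In each row below, $\mathcal{F}$ embeds into $\ell_1^k$ for some $k$ as on the left if and only if it embeds into $L_p$ for some $p$ as on the right.
\[
\begin{array}{lcl}
k\le n^{o(1)} &\Longleftrightarrow& p-1\ge\omega(1/\log n),\\[2pt]
k\le \exp\big((\log n)^{a+o(1)}\big) &\Longleftrightarrow& p-1\ge(\log n)^{-a-o(1)},\\[2pt]
k\le \exp\big((\log\log n)^{O(1)}\big) &\Longleftrightarrow& p-1\ge(\log\log n)^{-O(1)}.
\end{array}
\]
\end{restatable}

Hence, whenever a family fails to admit $n^{o(1)}$ dimensions, the method of Lee and Naor can prove it. In the other direction, one can establish dimension reduction by constructing an embedding into $L_p$, with no attention to the number of coordinates.

\subsection{Truncating Line Embeddings}

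A \emph{line embedding} of $(X,d)$ is a random function $f:X\to\R$. Its \emph{stretch} on a pair $x\ne y$ is
\[
\str_f(x,y)=\frac{|f(x)-f(y)|}{d(x,y)}.
\]
Suppose that every pair has expected stretch about $1$, and that the stretch never exceeds $A$. Then $O(A\log n)$ independent copies of $f$ form a good embedding into $\ell_1$. A $p$-stable projection of $L_p$ has the right expected stretch, but its tails are polynomial. Among $n^2$ pairs, some may be stretched by a power of $n$. However, the stretches above $K$ account for only an $O(K^{-(p-1)})$ fraction of the expectation.

\begin{definition}[Light line embedding]
A line embedding $f$ is \emph{$(K,\eta)$-light} if, for all $x\neq y$,
\[
\E\big[\str_f(x,y)\cdot\Ind\{\str_f(x,y)>K\}\big]\le\eta.
\]
\end{definition}

We cannot discard the samples that overstretch some pair, since almost every sample may do so. We repair each sample instead.

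\begin{restatable}[Lipschitz truncation]{theorem}{thmtrunc}\label{thm:trunc}
Let $f$ be a $(K,\eta)$-light line embedding of an $n$-point metric space. Let $L\ge1$ be an integer, and put $m=1+(\ln n)/L$. There is a line embedding $g$, determined by $f$, such that for all $x\ne y$:
\begin{enumerate}
\item[(1)] $\str_g(x,y)\le128\cdot8^L Km$ always.
\item[(2)] $\E[\str_{f-g}(x,y)]\le288\,\eta m$.
\end{enumerate}
\end{restatable}

The construction has three ingredients.

\emph{Increments.} At each scale we move every point to the representative of its cluster in a random partition. This writes $f(x)$ as a telescoping sum with one increment for each scale.

\emph{Clipping.} We clip each increment at about $K$ times its scale, and average the resulting sum over the partitions. The average is Lipschitz because nearby points usually have the same increments. Clipping is a rare event, and by lightness every difference $f(u)-f(v)$ has small expectation on an event this rare.

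\emph{Sparse scales.} The error made at one scale is proportional to the logarithmic growth of balls at that scale. These growth rates sum to $\ln n$, whatever the aspect ratio. We use only every $L$-th scale, starting at a random offset, so we pay $(\ln n)/L$. This last saving is needed for the first row of Corollary~\ref{cor:families}.

\subsection{Tightness}

The two parts of Theorem~\ref{thm:main} place $\log k$ between $1/\delta$ and $(\log\log n)/\delta$, up to constants. Both ends occur. The diamond graph shows that part (a) is tight (see Section~\ref{sec:tw2}), and the next theorem shows that part (b) is tight.

\begin{restatable}[Lower bound for subsets of $L_p$]{theorem}{thmlp}\label{thm:lp-lower}
Let $n$ be sufficiently large, and let $p=1+\delta$ with $(\ln n)^{-1/10}\le\delta\le1/20$. There is an $n$-point set $X\subseteq L_p$ such that $c_1^k(X)\ge(\ln n)^{1/20}$ for every $k\le(\ln n)^{1/(20\delta)}$.
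\end{restatable}

For $\delta\ge1/20$, the uniform metric already needs $\Omega(\log n)$ dimensions. So the worst-case dimension for embedding $n$ points of $L_p$ into $\ell_1$ with constant distortion is $(\log n)^{\Theta(1/(p-1))}$ throughout the range $(\ln n)^{-1/10}\le p-1\le1$.

We deduce Theorem~\ref{thm:lp-lower} from a statement about $\ell_1$ alone. It gives small subsets of $\ell_1^M$ for which even a modest saving in dimension is expensive.

\begin{restatable}[Small incompressible sets]{theorem}{thmrigid}\label{thm:rigid}
For all integers $q\ge2$ and $k\ge1$, there are $M\le2q^2k$ and a set $X\subseteq\ell_1^M$ with $\ln|X|=O(q\ln^3(qk))$ such that
\[
c_1^k(X)\ge\frac16\sqrt{\frac{q}{\ln 2k}}.
\]
\end{restatable}

It is easy to show that a \emph{linear} map from $\ell_1^M$ to $\ell_1^k$ must distort a random $q$-dimensional subspace. To treat nonlinear maps, one would normally average over a grid in $\R^M$, which takes at least $2^M$ points. We instead split the coordinates along a binary tree, and average only along one root-to-leaf path at a time. The number of points is then exponential in $q\cdot\polylog(M)$.

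\subsection{Graphical Models}

A distribution $P$ on $\{0,1\}^n$ defines the $\ell_1$ metric $d_P(i,j)=\Pr_P[X_i\ne X_j]$. In \cite{CCP23}, dimension reduction is proved for tree Ising models and ruled out for Bayesian networks of treewidth three. General networks of treewidth one (polytrees) and networks of treewidth two are Open Problems 1 and 2 of that paper. Its Open Problem 3 asks about Ising models on other graphs, including those of bounded treewidth.

\begin{restatable}[The boundary is at treewidth two]{theorem}{thmgm}\label{thm:gm}
\leavevmode
\begin{enumerate}
\item[(a)] If $P$ is a Bayesian network on $n$ binary variables whose underlying undirected graph is a tree, then $d_P$ embeds into $\ell_1^{O(\log^2n)}$ with distortion $O(1)$.
\item[(b)] For infinitely many $n$, there is a Bayesian network on $n$ binary variables, of treewidth two, whose metric needs $n^{\Omega(1/D^2)}$ dimensions in $\ell_1$ at distortion $D$. The same holds for a ferromagnetic Ising model of treewidth two with an external field at two vertices.
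\end{enumerate}
\end{restatable}

Both parts are short. Part (a) is a reduction to the main theorem of \cite{CCP23}, and part (b) is a more economical version of their realization of the diamond graph.

\section{Preliminaries and Notation}

\subsection{Notation}

We write $[M]=\{1,\dots,M\}$, and $v[a]$ for the $a$-th coordinate of a vector $v$. The closed ball of radius $r$ around $x$ is $B(x,r)$. A map $F$ has distortion at most $D$ if, after rescaling, $d(x,y)\le\|F(x)-F(y)\|\le D\,d(x,y)$ for all $x,y$. In a pseudometric we identify points at distance zero. All constants in asymptotic notation are absolute unless stated otherwise. Every finite subset of $L_p$ is isometric to a subset of $\ell_p^N$ for some $N$ \cite{Ball90}.

\subsection{Random Partitions}

We use the following analysis of the partitions of \cite{CKR05}.

\begin{lemma}[{\cite[Lemma 3.1]{MN07}}]\label{lem:mn}
For every finite metric space $X$ and every $r>0$, there is a random partition of $X$ into clusters of diameter at most $r$ such that, for all $x\in X$ and $0<t\le r/8$,
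\[
\Pr[B(x,t)\text{ lies in one cluster}]\ \ge\ \left(\frac{|B(x,r/8)|}{|B(x,r)|}\right)^{16t/r}.
\]
\end{lemma}

When $r$ is at least the diameter of $X$, we use the partition with one cluster. Order $X$ arbitrarily, with first point $x_0$. The \emph{random retraction at scale $r$} is the map $\pi:X\to X$ that sends each point to the first point of its cluster. It satisfies $d(x,\pi x)\le r$. It is the identity for small $r$, and it is constantly $x_0$ for large $r$. Since $1-e^{-u}\le u$, Lemma~\ref{lem:mn} gives
\begin{equation}\label{eq:sep}
\Pr[\pi x\ne\pi y]\le\frac{16\,d(x,y)}{r}\,\ln\frac{|B(x,r)|}{|B(x,r/8)|}\qquad\text{whenever }d(x,y)\le r/8.
\end{equation}

\subsection{Stable Random Variables}

For $1<p\le2$, a standard $p$-stable variable $Z$ has characteristic function $\varphi(t)=e^{-|t|^p}$. If $Z_1,\dots,Z_N$ are independent copies of $Z$, then $\sum_iZ_i\,v[i]$ has the same distribution as $\|v\|_pZ$. We also use two standard facts about a symmetric random variable $Z$ with characteristic function $\varphi$:
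\begin{equation}\label{eq:cf}
\Pr[|Z|>2/u]\le\frac1u\int_{-u}^{u}(1-\varphi(t))\,dt,
\qquad
\E|Z|=\frac2\pi\int_0^\infty\frac{1-\varphi(t)}{t^2}\,dt.
\end{equation}

\section{From $L_p$ to Low Dimensional $\ell_1$}

We first show that subsets of $L_p$ have light line embeddings. We then prove the truncation theorem and combine the two.

\subsection{$L_p$ Metrics Reduce to Light Line Embeddings}

The constant in the next lemma does not depend on $p$, which matters as $p$ tends to $1$.

\begin{lemma}[Stable projections are light]\label{lem:stable}
Let $X$ be a finite subset of $L_p$, where $p=1+\delta$ and $0<\delta\le1$. There is a line embedding $f$ of $X$ that has expected stretch exactly $1$ on every pair and is $(K,80K^{-\delta})$-light for every $K>0$.
\end{lemma}

\begin{proof}
Assume $X\subseteq\ell_p^N$. Put $\mu=\E|Z|$ and $f(x)=\mu^{-1}\sum_iZ_i\,x[i]$. The stretch of every pair is distributed as $|Z|/\mu$, so it has mean $1$.

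The first fact in \eqref{eq:cf}, with $1-\varphi(t)\le|t|^p$ and $u=2/s$, gives $\Pr[|Z|>s]\le(2/s)^p\le4s^{-p}$. Hence
\[
\E\big[|Z|\,\Ind\{|Z|>s\}\big]=s\Pr[|Z|>s]+\int_s^\infty\Pr[|Z|>t]\,dt\le4s^{-\delta}\Big(1+\frac1\delta\Big)\le\frac{8s^{-\delta}}{\delta}.
\]
The second fact, with $1-\varphi(t)\ge t^p/2$ on $[0,1]$, gives $\mu\ge1/(\pi\delta)\ge1/\pi$. Taking $s=K\mu$, we get
\[
\frac1\mu\,\E\big[|Z|\,\Ind\{|Z|>K\mu\}\big]\le\frac{8(K\mu)^{-\delta}}{\delta\mu}\le8\pi^{1+\delta}K^{-\delta}\le80K^{-\delta}.\qedhere
\]
\end{proof}

\subsection{Truncating Light Line Embeddings}

\thmtrunc*

\textbf{Construction.} Let $\Lambda=8^L$. Choose $s$ uniformly from $\{0,\dots,L-1\}$, and put $r_j=8^s\Lambda^j$ for $j\in\Z$. Let $\pi_j$ be a random retraction at scale $r_j$. All these choices are independent of $f$. The \emph{increments} of $f$ at $x$ are
\[
a_j(x)=f(\pi_jx)-f(\pi_{j+1}x).
\]
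Only finitely many are nonzero, and they sum to $f(x)-f(x_0)$. Note that $d(\pi_jx,\pi_{j+1}x)\le2r_{j+1}$. Let $b_j(x)$ be the point of the interval $[-2Kr_{j+1},2Kr_{j+1}]$ nearest to $a_j(x)$, and let $e_j(x)=a_j(x)-b_j(x)$ be the part that is clipped off. Define
\[
g(x)=f(x_0)+\E_{s,\pi}\sum_jb_j(x),\qquad\text{so that}\qquad f(x)-g(x)=\E_{s,\pi}\sum_je_j(x).
\]
These expectations are taken with $f$ held fixed.

\textbf{Analysis.} Fix $x\ne y$, and let $\rho=d(x,y)$. For a given $s$, let $J$ be the least index with $r_J\ge8\rho$, and put
\[
\gamma_j=\ln\frac{|B(x,r_j)|}{|B(x,r_j/8)|},\qquad\Gamma=\sum_{j\in\Z}\gamma_j.
\]
By \eqref{eq:sep},
\begin{equation}\label{eq:qj}
\Pr_\pi[\pi_jx\ne\pi_jy]\le16\rho\gamma_j/r_j\qquad\text{for all }j\ge J.
\end{equation}
As $s$ and $j$ vary, $r_j$ takes each value $8^i$, $i\in\Z$, exactly once. The sum of the growth rates therefore telescopes:
\begin{equation}\label{eq:telescope}
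\E_s[1+\Gamma]=1+\frac1L\sum_{i\in\Z}\ln\frac{|B(x,8^i)|}{|B(x,8^{i-1})|}=1+\frac{\ln n}{L}=m.
\end{equation}

\begin{claim}[Bounded stretch]\label{claim:lip}
For every $f$ and every $s$, we have $\E_\pi\sum_j|b_j(x)-b_j(y)|\le128K\Lambda\rho(1+\Gamma)$.
\end{claim}

\begin{proof}
Each term is at most $4Kr_{j+1}$. Since $r_J<8\Lambda\rho$, the terms with $j<J$ sum to at most $\frac87\cdot4Kr_J\le37K\Lambda\rho$. For $j\ge J$, the term vanishes unless $\pi_j$ or $\pi_{j+1}$ separates $x$ from $y$. By \eqref{eq:qj}, its expectation is at most
\[
4Kr_{j+1}\left(\frac{16\rho\gamma_j}{r_j}+\frac{16\rho\gamma_{j+1}}{r_{j+1}}\right)\le64K\Lambda\rho(\gamma_j+\gamma_{j+1}).
\]
These bounds sum to at most $128K\Lambda\rho\Gamma$.
\end{proof}

To bound the error, we first record what lightness says about rare events.

\begin{claim}[Rare events carry little]\label{claim:rare}
For any $u,v\in X$ and any event $\mathcal{E}$ of probability at most $2\eta/K$,
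\[
\E_f\big[|f(u)-f(v)|\,\Ind_{\mathcal{E}}\big]\le3\eta\,d(u,v).
\]
\end{claim}

\begin{proof}
Assume $u\neq v$. The outcomes with $\str_f(u,v)>K$ contribute at most $\eta\,d(u,v)$. The others contribute at most $K\,d(u,v)\Pr[\mathcal{E}]$.
\end{proof}

\begin{claim}[Small error]\label{claim:error}
For every $s$, we have $\E_\pi\E_f\sum_j|e_j(x)-e_j(y)|\le288\eta\rho(1+\Gamma)$.
\end{claim}

\begin{proof}
Fix the retractions. If $e_j(x)\ne0$, then the points $\pi_jx$ and $\pi_{j+1}x$ are distinct and $f$ stretches them by more than $K$. Lightness and Markov's inequality therefore give
\begin{equation}\label{eq:ej}
\E_f|e_j(x)|\le2\eta r_{j+1},\qquad\Pr_f[e_j(x)\ne0]\le\eta/K,
\end{equation}
and the same holds for $y$. We treat the fine and the coarse scales separately.

\noindent Case 1: $j\le J-2$. By \eqref{eq:ej} and $r_{J-1}<8\rho$, these terms contribute at most
\[
\sum_{j\le J-2}4\eta r_{j+1}\le\tfrac87\cdot4\eta r_{J-1}\le37\eta\rho.
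\]

\noindent Case 2: $j\ge J-1$. Let $\mathcal{E}_j$ be the event that $e_j(x)$ or $e_j(y)$ is nonzero. It has probability at most $2\eta/K$. The clipped-off part is a $1$-Lipschitz function of the increment, so
\[
|e_j(x)-e_j(y)|\le\big(|f(\pi_jx)-f(\pi_jy)|+|f(\pi_{j+1}x)-f(\pi_{j+1}y)|\big)\,\Ind_{\mathcal{E}_j}.
\]
Writing $\Delta_j=d(\pi_jx,\pi_jy)$, Claim~\ref{claim:rare} gives
\[
\E_f|e_j(x)-e_j(y)|\le3\eta(\Delta_j+\Delta_{j+1}).
\]
Now we average over the retractions. We always have $\Delta_j\le\rho+2r_j$, so $\Delta_{J-1}\le17\rho$. For $j\ge J$ we have $\Delta_j\le3r_j\,\Ind\{\pi_jx\ne\pi_jy\}$, so \eqref{eq:qj} gives $\E_\pi\Delta_j\le48\rho\gamma_j$. These terms contribute at most $3\eta(17\rho+96\rho\Gamma)$.

The two cases together give $\eta\rho(88+288\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trunc}]
Average Claims~\ref{claim:lip} and~\ref{claim:error} over $s$ using \eqref{eq:telescope}, and apply the triangle inequality to the formulas for $g$ and $f-g$.
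\end{proof}

\subsection{Completing the Characterization}

\thmmain*

\begin{proof}
For (a), every $v\in\R^k$ satisfies $\|v\|_p\le\|v\|_1\le k^{1-1/p}\|v\|_p$, and $k^{1-1/p}\le k^{p-1}=e^\epsilon$.

For (b), it suffices to embed an $n$-point set $X\subseteq L_p$ with distortion $1+\epsilon$. Let $f$ be the line embedding of Lemma~\ref{lem:stable}. Set
\[
L=\lceil1/\delta\rceil,\qquad m'=1+\delta\ln n,\qquad K=\big(10\cdot288\cdot80\cdot m'/\epsilon\big)^{1/\delta}.
\]
Then $1+(\ln n)/L\le m'$ and $8^L\le64^{1/\delta}$. Apply Theorem~\ref{thm:trunc} with $\eta=80K^{-\delta}$. The resulting line embedding $g$ has expected stretch in $[1-\epsilon/10,\,1+\epsilon/10]$ on every pair, and its stretch never exceeds
\[
A=128\cdot64^{1/\delta}Km'.
\]

Let $g_1,\dots,g_k$ be independent copies of $g$, and put $F=\frac1k(g_1,\dots,g_k)$. For each pair, the ratio $\|F(x)-F(y)\|_1/d(x,y)$ is an average of $k$ independent variables in $[0,A]$ with mean at least $1/2$. By the Chernoff bound, it is within a factor $1\pm\epsilon/10$ of its mean, except with probability $2\exp(-\epsilon^2k/(600A))$. If $C$ is large enough, the assumed bound on $k$ makes this probability at most $1/n^2$. So some choice of $F$ works for all pairs. Its distortion is at most $\big(\frac{1+\epsilon/10}{1-\epsilon/10}\big)^2\le1+\epsilon$.
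\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
Use Theorem~\ref{thm:main} with $\epsilon=1$. Part (a) turns a dimension $k\ge3$ into $p-1=1/\ln k$, which proves each implication from left to right. Part (b) turns $p-1=\delta$ into a dimension $k$ with
\[
\ln k=O\left(\frac{\ln(2+\delta\ln n)}{\delta}+\ln\ln n\right).
\]
If $\delta\ln n\to\infty$, this is $o(\ln n)$, which proves the first row. It is always $O((\ln\ln n)/\delta)$, which proves the other two.
\end{proof}

\section{Small Incompressible Sets}

We now prove Theorem~\ref{thm:rigid} and deduce Theorem~\ref{thm:lp-lower}. Fix $q\ge2$ and $k\ge1$. Let $M=2^h$ be the power of two with $q^2k\le M<2q^2k$. We give $\R^M$ the normalized $\ell_1$ norm $\|x\|=\frac1M\sum_i|x[i]|$. The standard basis vectors of $\R^M$ are $\mathbf{b}_1,\dots,\mathbf{b}_M$, and those of $\Z^q$ are $\mathbf{e}_1,\dots,\mathbf{e}_q$.

\subsection{The Linear Obstruction}

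\begin{lemma}[Linear maps contract]\label{lem:linear}
There are $\omega_1,\dots,\omega_M\in\{\pm1\}^q$ such that, for all $z_1,\dots,z_M\in\R^k$,
\[
\frac1q\sum_{a=1}^q\Big\|\sum_{i=1}^M\omega_i[a]\,z_i\Big\|_1\le3\sqrt{\frac{\ln2k}{q}}\cdot M\max_i\|z_i\|_1.
\]
\end{lemma}

\begin{proof}
Choose the $\omega_i$ independently and uniformly. Fix $s_1,\dots,s_k\in\{\pm1\}^q$. The variables $\max_j|\langle s_j,\omega_i\rangle|$, for $i\in[M]$, are independent and lie in $[0,q]$. By the usual bound on a maximum of subgaussian variables, each has mean at most $\sqrt{2q\ln2k}$. By Hoeffding's inequality, their average exceeds this by $\sqrt q$ with probability at most $e^{-2M/q}\le e^{-2qk}$. There are $2^{qk}$ choices of $s_1,\dots,s_k$. So we can fix the $\omega_i$ such that
\[
\frac1M\sum_{i=1}^M\max_j|\langle s_j,\omega_i\rangle|\le3\sqrt{q\ln2k}\qquad\text{for all }s_1,\dots,s_k\in\{\pm1\}^q.
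\]
Given $z_1,\dots,z_M$, let $s_j[a]\in\{\pm1\}$ be the sign of $\sum_i\omega_i[a]z_i[j]$. Then
\[
\sum_a\Big\|\sum_i\omega_i[a]z_i\Big\|_1=\sum_i\sum_jz_i[j]\,\langle s_j,\omega_i\rangle\le\sum_i\|z_i\|_1\max_j|\langle s_j,\omega_i\rangle|,
\]
and the lemma follows.
\end{proof}

\subsection{Linearizing on Few Points}

\textbf{The point set.} Fix the vectors $\omega_i$ of Lemma~\ref{lem:linear}. For $I\subseteq[M]$ and $u\in\Z^q$, put
\[
T_Iu=\sum_{i\in I}\langle\omega_i,u\rangle\,\mathbf{b}_i,\qquad T=T_{[M]}.
\]
Then $\|T_Iu\|\le\frac{|I|}{M}\|u\|_1$ and $\|T_I\mathbf{e}_a\|=\frac{|I|}{M}$.

Arrange the dyadic intervals of $[M]$ in a binary tree, with the root $[M]$ at depth $0$ and the singletons at depth $h$. For a node $I$, let $\mathcal{A}(I)$ consist of the root and both children of every proper ancestor of $I$. Thus $I\in\mathcal{A}(I)$. If $I$ has children $I_1,I_2$, then $\mathcal{A}(I_1)=\mathcal{A}(I_2)=\mathcal{A}(I)\cup\{I_1,I_2\}$. Set
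\[
B=12q^2h,\qquad R_t=B^{h+1-t}\quad(0\le t\le h),\qquad N=BR_0,
\]
and define
\[
X=\Big\{\sum_{J\in\mathcal{A}(I)}T_Ju_J\ :\ I\text{ is a leaf, and }u_J\in\{-2N,\dots,2N\}^q\text{ for all }J\in\mathcal{A}(I)\Big\}.
\]
We have $|X|\le M(4N+1)^{q(2h+1)}$ and $\ln N=O(h^2)$. Hence $\ln|X|=O(qh^3)=O(q\ln^3(qk))$.

\textbf{Averaged derivatives.} Let $F:X\to\R^k$ satisfy $\|x-y\|\le\|F(x)-F(y)\|_1\le D\|x-y\|$ for all $x,y\in X$. For each node $J$ of depth $t$, let $U_J$ be uniform in $\{0,\dots,R_t-1\}^q$, independently for different nodes. For a base point $v\in\{0,\dots,N-1\}^q$, define
\[
Y_I=Tv+\sum_{J\in\mathcal{A}(I)}T_JU_J,\qquad\theta_a(I)=\E\big[F(Y_I+T_I\mathbf{e}_a)-F(Y_I)\big].
\]
Every point at which we evaluate $F$ below is of the form $\sum_{J\in\mathcal{A}(I)}T_Ju_J$ for some node $I$, with all coefficients between $-1$ and $2N$. It therefore lies in $X$. We will use that adding $\mathbf{e}_a$ to $U_J$ changes its distribution by at most $1/B$ in total variation.

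The next two claims show that $F$ behaves like a linear map, and the third shows that this map does not contract.

\begin{claim}[Additivity]\label{claim:add}
If $I$ has children $I_1$ and $I_2$, then
\[
\|\theta_a(I)-\theta_a(I_1)-\theta_a(I_2)\|_1\le\frac{3Dq}{B}\cdot\frac{|I|}{M}.
\]
\end{claim}

\begin{proof}
Let $t$ be the depth of $I$, and put $W=T_{I_1}U_{I_1}+T_{I_2}U_{I_2}$. Then $\|W\|\le qR_{t+1}|I|/M$. Both $Y_{I_1}$ and $Y_{I_2}$ equal $Y:=Y_I+W$. We compare the two sides with
\[
\theta'=\E[F(Y+T_I\mathbf{e}_a)-F(Y)].
\]

Let $Y^-$ and $Y^+$ be obtained from $Y_I$ by replacing $U_I[a]$ with $0$ and with $R_t$, respectively. The averages over $U_I[a]$ telescope, so
\[
\theta_a(I)=\frac{\E[F(Y^+)-F(Y^-)]}{R_t},\qquad\theta'=\frac{\E[F(Y^++W)-F(Y^-+W)]}{R_t}.
\]
Hence $\|\theta_a(I)-\theta'\|_1\le2D\,\E\|W\|/R_t\le\frac{2Dq}{B}\cdot\frac{|I|}{M}$.

Next let $\Phi(y)=F(y+T_{I_2}\mathbf{e}_a)-F(y)$, so that $\|\Phi(y)\|_1\le D|I|/(2M)$. Since $T_I=T_{I_1}+T_{I_2}$,
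\[
\theta'-\theta_a(I_1)-\theta_a(I_2)=\E\,\Phi(Y+T_{I_1}\mathbf{e}_a)-\E\,\Phi(Y).
\]
The two arguments of $\Phi$ are within $1/B$ in total variation. So this vector has norm at most $\frac DB\cdot\frac{|I|}{M}$.
\end{proof}

\begin{claim}[Leaves]\label{claim:leaf}
Let $z_i=\E[F(Y_{\{i\}}+\mathbf{b}_i)-F(Y_{\{i\}})]$. Then $\|z_i\|_1\le D/M$, and for every $a$,
\[
\|\theta_a(\{i\})-\omega_i[a]\,z_i\|_1\le\frac{2D}{BM}.
\]
\end{claim}

\begin{proof}
Write $Y=Y_{\{i\}}$ and $\Phi(y)=F(y+\mathbf{b}_i)-F(y)$. Then $\|\Phi(y)\|_1\le D/M$ and $z_i=\E\,\Phi(Y)$. We have $T_{\{i\}}\mathbf{e}_a=\omega_i[a]\,\mathbf{b}_i$. If $\omega_i[a]=1$, then $\theta_a(\{i\})=z_i$. If $\omega_i[a]=-1$, then $\theta_a(\{i\})=-\E\,\Phi(Y+T_{\{i\}}\mathbf{e}_a)$, and $Y+T_{\{i\}}\mathbf{e}_a$ is within $1/B$ of $Y$ in total variation.
\end{proof}

\begin{claim}[Root]\label{claim:root}
There is a base point $v$ for which $\frac1q\sum_a\|\theta_a([M])\|_1\ge1-2Dq/B$.
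\end{claim}

\begin{proof}
For $v\in\{0,\dots,N\}^q$, let $\bar F(v)=\E\,F(Tv+TU_{[M]})$. Then
\[
\|\bar F(v)-F(Tv)\|_1\le DqR_0=DqN/B.
\]
At the base point $v$ we have $\theta_a([M])=\bar F(v+\mathbf{e}_a)-\bar F(v)$. Consider a line of $N$ base points in direction $\mathbf{e}_a$, starting from a point $w$ with $w[a]=0$. Along it, these vectors sum to $\bar F(w+N\mathbf{e}_a)-\bar F(w)$. Since $\|T(N\mathbf{e}_a)\|=N$, this sum has norm at least $N-2DqN/B$. So, for each $a$, the average of $\|\theta_a([M])\|_1$ over all base points is at least $1-2Dq/B$. Now average over $a$.
\end{proof}

\thmrigid*

\begin{proof}
We may assume $D\le q$, since otherwise the bound holds. Fix the base point of Claim~\ref{claim:root}. Sum Claim~\ref{claim:add} over the $h$ levels of internal nodes, and Claim~\ref{claim:leaf} over the leaves. This gives
\[
\Big\|\theta_a([M])-\sum_i\omega_i[a]z_i\Big\|_1\le\frac{3Dqh+2D}{B}\le\frac{4Dqh}{B}.
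\]
With Claim~\ref{claim:root} and the choice of $B$, we obtain
\[
\frac1q\sum_a\Big\|\sum_i\omega_i[a]z_i\Big\|_1\ge1-\frac{6Dqh}{B}\ge\frac12.
\]
By Lemma~\ref{lem:linear} and $\|z_i\|_1\le D/M$, the left side is at most $3D\sqrt{(\ln2k)/q}$.
\end{proof}

\subsection{Passing to $L_p$}

\thmlp*

\begin{proof}
Let $\lambda=\ln n$, $q=\lfloor\sqrt\lambda\rfloor$ and $k=\lfloor\lambda^{1/(20\delta)}\rfloor$. It suffices to treat this largest value of $k$. Since $1/\delta\le\lambda^{0.1}$, we have $\ln(2qk)=O(\lambda^{0.1}\ln\lambda)$. The set $X\subseteq\R^M$ of Theorem~\ref{thm:rigid} thus has $\ln|X|=O(\lambda^{0.8}\ln^3\lambda)$, so $|X|\le n$ for large $n$. With the $\ell_1$ metric, it needs distortion $\Omega(\lambda^{0.2}/\sqrt{\ln\lambda})$ in $\ell_1^k$.

Now give $X$ the $\ell_p$ metric. The two metrics agree up to scaling and a factor of
\[
M^{1-1/p}\le(2\lambda k)^\delta\le2\lambda^{0.1}.
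\]
So $X$ still needs distortion $\Omega(\lambda^{0.1}/\sqrt{\ln\lambda})$, which is at least $\lambda^{1/20}$ for large $n$. Adding points to reach exactly $n$ does not lower the distortion.
\end{proof}

\section{Graphical Models}

\subsection{Polytrees Reduce to Tree Ising Models}

Theorem 1 of \cite{CCP23} states that the metric of any tree Ising model on $n$ variables embeds into $\ell_1^{O(\log^2n)}$ with distortion $O(1)$. By taking limits, it covers every distribution on $\{0,1\}^n$ that is Markov with respect to a tree. Part (a) of Theorem~\ref{thm:gm} therefore follows from the next lemma.

\begin{lemma}[Polytree to tree]
Let $P$ be a Bayesian network on binary variables whose underlying undirected graph is a tree. Let $Q$ be the distribution that is Markov with respect to this undirected tree and has the same marginal as $P$ on every edge. Then $\frac12d_P\le d_Q\le\frac32d_P$.
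\end{lemma}

\begin{proof}
Fix $i\ne j$ and consider the path between them.

\noindent Case 1: The path contains no collider $u\to v\leftarrow w$. Then each interior vertex d-separates the two sides of the path. The variables on the path form a Markov chain under $P$, as they do under $Q$, and consecutive pairs have the same marginals. Hence $d_P(i,j)=d_Q(i,j)$.

\noindent Case 2: The path contains a collider $u\to v\leftarrow w$. Under $P$, the variables $X_i,X_j$ are then independent, and so are $X_u,X_w$. If some variable on the path is constant, then $X_i,X_j$ are independent under $Q$ as well, and the two distances agree.

Otherwise, let $\varrho$ denote correlation coefficients under $Q$. On edges they are the same as under $P$. Since $X_u$ and $X_w$ are uncorrelated under $P$, Bessel's inequality gives $\varrho_{uv}^2+\varrho_{vw}^2\le1$. Thus $|\varrho_{uv}\varrho_{vw}|\le1/2$. Correlations multiply along a Markov chain of binary variables, so $|\varrho_{ij}|\le1/2$. Put $\alpha=\Pr[X_i=1]$, $\beta=\Pr[X_j=1]$ and $\sigma=\sqrt{\alpha(1-\alpha)\beta(1-\beta)}$. Then
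\[
d_P(i,j)=\alpha(1-\beta)+\beta(1-\alpha)\ge2\sigma,\qquad d_Q(i,j)=d_P(i,j)-2\varrho_{ij}\sigma.
\]
It follows that $|d_Q(i,j)-d_P(i,j)|\le d_P(i,j)/2$.
\end{proof}

\subsection{Treewidth Two}\label{sec:tw2}

We use the short diagonals inequality of Lee and Naor \cite{LN04}. For $1<p\le2$ and $u,v,x,y\in L_p$,
\begin{equation}\label{eq:diag}
\|u-v\|_p^2+(p-1)\|x-y\|_p^2\le\|u-x\|_p^2+\|x-v\|_p^2+\|v-y\|_p^2+\|y-u\|_p^2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gm}(b)]
\textbf{The Bayesian network.} Start with one edge $st$ at level $0$, and set $X_s=0$ and $X_t=1$. For $j=1,\dots,h$ and each edge $uv$ at level $j-1$, add two \emph{twin} vertices $x,y$, each with parents $u$ and $v$. The four new edges have level $j$. Each new vertex copies the value of one of its two parents, chosen uniformly and independently. The graph is a $2$-tree, so it has treewidth two, and it has $n=\Theta(4^h)$ vertices.

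By induction, the ends of an edge at level $j$ are at distance $2^{-j}$. Each of the $4^{j-1}$ pairs of twins created at step $j$ is also at distance $2^{-j}$. Consider a map into $L_p$ that contracts no distance and expands by at most $D'$. Sum \eqref{eq:diag} over all pairs of twins. The edges at levels $1,\dots,h-1$ cancel, and we get
\[
1+(p-1)\sum_{j=1}^h4^{j-1}\cdot4^{-j}\le4^h\cdot D'^2\,4^{-h}.
\]
Thus $c_p^2\ge1+(p-1)h/4$ for this metric. If it embeds into $\ell_1^k$ with distortion $D$, where $k\geq 3$, then Theorem~\ref{thm:main}(a) gives $e^2D^2\ge h/(4\ln k)$. That is, $k\ge n^{\Omega(1/D^2)}$.

\textbf{The Ising model.} Keep only the edges at level $h$, and give each of them the ferromagnetic coupling $\beta$. Put fields of strength $4^h\beta$ at $s$ and $t$, favoring $X_s=0$ and $X_t=1$. As $\beta\to\infty$, the model converges to the uniform distribution on those assignments with $X_s=0$ and $X_t=1$ that cut the fewest edges at level $h$.

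Any assignment cuts at least twice as many edges at level $j$ as at level $j-1$. Equality holds exactly when every vertex created at step $j$ agrees with one of its parents. So the minimizers are exactly the assignments in the support of the Bayesian network. Each of them cuts $2^{j}$ edges at level $j$, so the network gives them equal probability. The Ising model therefore converges to the network. For large $\beta$, all the distances used above are within a factor $2$ of their limits, and the same lower bound follows.
\end{proof}

This example also shows that Theorem~\ref{thm:main}(a) is tight. Like every $n$-point $\ell_1$ metric, it embeds isometrically into $\ell_1^k$ with $k=n^2$ \cite{Ball90}. Yet its distortion in $L_p$ is unbounded as soon as $(p-1)\ln k$ is unbounded.

\section{Discussion and Open Problems}

\subsection{Dimension Reduction in $\ell_1$}

Our characterization applies to each metric separately. We do not determine the worst-case dimension for arbitrary subsets of $\ell_1$, but Theorem~\ref{thm:main} turns that question into one with no constraint on the dimension.

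\begin{openproblem}
For $1<p\le2$, does every $n$-point subset of $\ell_1$ embed into $L_p$ with distortion $O\big(1+\sqrt{(p-1)\log n}\big)$?
\end{openproblem}

The case $p=2$ is a theorem of Chang, Naor and Ren \cite{CNR24}. A positive answer for all $p$ would give dimension $n^{O((\log D)/D^2)}\polylog(n)$ at large distortion $D$. This would match the Brinkman--Charikar bound up to the factor $\log D$ in the exponent.

For fixed $p$, we know the exponent of $\log n$ only up to a constant factor. Theorem~\ref{thm:main} gives dimension $O_p\big((\log n)^{3+1/(p-1)}\big)$ at constant distortion. Taking $q=\lfloor\ln n/(\ln\ln n)^4\rfloor$ in the proof of Theorem~\ref{thm:lp-lower} shows that $(\log n)^{p/(2(p-1))-2-o(1)}$ dimensions are needed. As $p\to1$, the two exponents differ by a factor tending to two.

\begin{openproblem}
For fixed $1<p<2$, what is the infimum of all $a$ such that every $n$-point subset of $L_p$ embeds into $\ell_1^{O((\log n)^a)}$ with constant distortion?
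\end{openproblem}

\subsection{Embedding Probability Distributions}

Theorem~\ref{thm:gm} shows that bounded treewidth does not give dimension reduction for Ising models, even ferromagnetic ones. Our example depends on an external field that forces two vertices to disagree. We do not know whether the field is necessary. By Corollary~\ref{cor:families}, the question of $n^{o(1)}$ dimensions for models without a field is equivalent to the following.

\begin{openproblem}
Let $P$ be a ferromagnetic Ising model with no external field, on an arbitrary graph with $n$ vertices. Does $d_P$ embed into $L_p$ with constant distortion for some $p=1+\omega(1/\log n)$?
\end{openproblem}

\end{document}
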